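\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\pH}{{}^{\mathrm p}\mathcal H}
\DeclareMathOperator{\spec}{Spec}
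\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\title[Intersection multiplicities below the middle dimension]{Intersection Multiplicities below the Middle Dimension in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D22, 14C17, 14F20, 14F43}

\begin{document}

\begin{abstract}
We study intersection multiplicities over formally equidimensional Noetherian local rings with arbitrary singularities. We prove that, in every characteristic, a module of dimension less than half the dimension of the ring has zero Euler characteristic against every perfect complex with homology of finite length. For rings containing a field, exactly half the dimension is also allowed. This proves the conjecture of Dao and Kurano on numerically trivial cycles, without its isolated singularity hypothesis, except for cycles of exactly half the dimension in mixed characteristic. The proof does not use the weight-monodromy conjecture. As an application, we extend the vanishing theorem of Roberts and Gillet--Soul\'e to rings which are complete intersections outside a locus of at most a quarter of their dimension.
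\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An old problem in local algebra is to determine how much of Serre's theory of intersection multiplicities \cite{Ser} survives over a singular ring. Let $R$ be a Noetherian local ring of dimension $d$. If $M$ and $N$ are finitely generated modules such that $M$ has finite projective dimension and $M\otimes N$ has finite length, their intersection multiplicity is
\[
\chi(M,N)=\sum_a(-1)^a\length\Tor_a^R(M,N).
\]
When $R$ is regular, Roberts \cite{Ro1} and Gillet--Soul\'e \cite{GS} proved that $\chi(M,N)=0$ whenever $\dim M+\dim N<d$. For singular rings this is false. Dutta, Hochster and McLaughlin \cite{DHM} found a counterexample over the three-dimensional quadric cone, with $\dim M=0$ and $\dim N=2$.

Vanishing does persist when $N$ is very small: Foxby \cite{Fox} proved it when $\dim N\le1$ and $M$ has grade at least two. To organize such statements, Kurano \cite{Kur} introduced numerical equivalence of cycles on a local ring. Building on work of Roberts and Srinivas \cite{RS}, he showed that for the cone over a smooth projective variety the standard conjectures force all cycles of dimension at most $d/2$ to be numerically trivial \cite[Remark 7.12]{Kur}. Dao and Kurano then conjectured the same for every local domain with an isolated singularity \cite[Conjecture 3.2(2)]{DK}.

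Here we allow arbitrary singularities, and our main concern is mixed characteristic. Over a field the bound $d/2$ is explained by intersection cohomology. A class of degree at most $d$ supported at a point has zero image in intersection cohomology, and by the decomposition theorem it therefore vanishes on a resolution. No general decomposition theorem is known over a $p$-adic ring, where the question is tied to the weight-monodromy conjecture. We avoid it by compactifying and treating the two fibres separately. Weights on the special fibre show that a local Chern character of small degree is the boundary of a class on the generic fibre, and that this class is killed by the hyperplane class. The hard Lefschetz theorem in characteristic zero then disposes of it.

\subsection{Statement of results}
A \emph{perfect complex} over $R$ is a bounded complex $F$ of finitely generated free modules, and $\Supp F$ is the support of its homology. For a bounded complex $C$ with homology of finite length we put $\chi(C)=\sum(-1)^a\length H_a(C)$. Recall that $R$ is \emph{formally equidimensional} if its completion is equidimensional. Excellent local domains and Cohen--Macaulay local rings have this property.

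\begin{theorem}\label{thm:main}
Let $(R,\m)$ be a formally equidimensional Noetherian local ring of dimension $d$. Let $F$ be a perfect complex and $N$ a finitely generated module with $\Supp F\cap\Supp N=\{\m\}$. If
\[
\dim\Supp F+2\dim N<d,
\]
then $\chi(F\otimes N)=0$. If $R$ contains a field and $\dim\Supp F<d$, the same holds when $\dim\Supp F+2\dim N=d$.
\end{theorem}

In particular $\chi(M,N)=0$ whenever $\dim M+2\dim N<d$, with no assumption on the projective dimension of $N$. Writing $\overline{A_i(R)}$ for the group of $i$-dimensional cycles modulo numerical equivalence, we obtain the following.

\begin{corollary}\label{cor:numerical}
Let $R$ be an equidimensional quotient of a regular local ring, with $\dim R=d>0$. Then $\overline{A_i(R)}_\QQ=0$ for $i<d/2$. If $d$ is odd or $R$ contains a field, then $\overline{A_i(R)}_\QQ=0$ for all $i\le d/2$.
\end{corollary}

\begin{remark}
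One case of \cite[Conjecture 3.2(2)]{DK} is not proved here, namely $i=d/2$ for rings of mixed characteristic and even dimension. See Section \ref{sec:conjectures}.
\end{remark}

\begin{remark}
The range in Corollary \ref{cor:numerical} is sharp for odd $d$. By \cite{RS}, on the cone $\sum_{j=1}^m x_jy_j=0$ over a field, which has dimension $2m-1$, the $m$-dimensional cycle $V(x_1,\dots,x_m)$ is not numerically trivial. For $m=2$ there are examples of mixed characteristic as well \cite[Corollary 1.3]{DK}.
\end{remark}

Suppose now that both modules have finite projective dimension. Then vanishing in Serre's full range is known over complete intersections \cite{Ro1,GS} and over rings whose singular locus has dimension at most one \cite{Ro2}. (See \cite{Ma,KC} for recent counterexamples to several proposed extensions of Serre's theorems.) Theorem \ref{thm:main} allows the bad locus to grow linearly with $d$.

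\begin{theorem}\label{thm:two}
Let $(R,\m)$ be an equidimensional quotient of a regular local ring, with $\dim R=d$. Assume that the locus where $R$ is not a complete intersection has dimension at most $d/4$. If $F$ and $G$ are perfect complexes with $\Supp F\cap\Supp G=\{\m\}$ and
\[
\dim\Supp F+\dim\Supp G<d,
\]
then $\chi(F\otimes G)=0$.
\end{theorem}

\section{Background results}

Throughout, $\ell$ is a prime invertible on the schemes under consideration. We use $\ell$-adic cohomology only for schemes of finite type over an algebraically closed field, a finite field, a finite extension of $\QQ_p$, or the ring of integers of such an extension. For these schemes the cohomology groups with finite coefficients are finite, so exact sequences and spectral sequences pass to the limit. Cohomology is absolute cohomology unless an extension of scalars is indicated.

\subsection{Euler characteristics and Chern characters with supports}
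Let $V$ be a field or a complete discrete valuation ring, with residue field $k$. Let $X$ be a projective $V$-scheme and $F$ a perfect complex on $X$ which is acyclic outside $X_k$. For a coherent sheaf $\N$ on $X$ set
\[
\chi_F(\N)=\sum_a(-1)^a\length_V H^a(X,F\otimes^L\N).
\]
This is additive in $\N$. If $\rho\colon T\to X$ is projective, we write $\chi_F(T)$ for $\chi_{L\rho^*F}(\OO_T)$.

\begin{lemma}\label{lem:devissage}
Suppose that every integral closed subscheme $W\subseteq X$ of dimension at most $i$ has a projective alteration $T\to W$ with $\chi_F(T)=0$. Then $\chi_F(\N)=0$ whenever $\dim\Supp\N\le i$.
\end{lemma}
\begin{proof}
We use induction on the dimension of the support, and may assume $\N=\OO_W$. If $\rho\colon T\to W$ is the alteration, then $[R\rho_*\OO_T]-(\deg\rho)[\OO_W]$ is a combination of sheaves with smaller support. The projection formula gives $(\deg\rho)\chi_F(\OO_W)=\chi_F(T)=0$.
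\end{proof}

A perfect complex $F$ on a possibly singular scheme $X$, acyclic outside a closed subset $Z$, has Chern characters with supports
\[
\ch^Z_j(F)\in H^{2j}_Z(X,\Ql(j)).
\]
They commute with arbitrary pullback and with enlarging $Z$, and for $Z=X$ they are the usual classes. They go back to \cite{Gil}. We use the version obtained by mapping $K$-theory to homotopy $K$-theory \cite{Cis} and then applying the $\ell$-adic Chern character of \cite{Deg}.

The Riemann--Roch theorem with supports \cite[\S4]{Deg} says that if $f\colon T\to S$ is a projective morphism of regular schemes, $Z\subseteq S$ is closed, and $F$ is a perfect complex on $T$ acyclic outside $f^{-1}(Z)$, then
\begin{equation}\label{eq:rr}
\ch^Z(Rf_*F)=f_*\bigl(\ch^{f^{-1}(Z)}(F)\cdot\td(T_f)\bigr).
\end{equation}
Here $T_f$ is the virtual tangent bundle and $f_*$ is the Gysin map.

\begin{lemma}\label{lem:rr}
Let $V$ be an algebraically closed field or the ring of integers of a finite extension of $\QQ_p$. Let $T$ be an integral regular scheme of dimension $i$, projective and flat over $V$, and let $F$ be a perfect complex on $T$ acyclic outside $T_k$. If $\ch_j^{T_k}(F)=0$ for all $j\le i$, then $\chi_F(T)=0$.
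\end{lemma}
\begin{proof}
Over a field this follows from the Hirzebruch--Riemann--Roch theorem. Otherwise let $s$ be the closed point of $S=\spec V$. The Gysin map lowers degrees by $2(i-1)$, so the component of the right side of \eqref{eq:rr} in $H^2_s(S,\Ql(1))\simeq\Ql$ involves only the classes $\ch_j^{T_k}(F)$ with $j\le i$. The corresponding component of the left side is $\chi_F(T)$ times the class of $s$.
\end{proof}

The applications use the analogous theory for Chow groups; see \cite[Chapters 18 and 20]{Ful} and \cite{Ro3}. Let $(R,\m)$ be a quotient of a regular local ring. For each closed subset $Z\subseteq\spec R$ there is a Riemann--Roch isomorphism $\tau\colon G_0(Z)_\QQ\to A_*(Z)_\QQ$. A perfect complex $F$ with support $Y$ has bivariant localized Chern characters
\[
\ch_a(F)\colon A_e(Z)_\QQ\to A_{e-a}(Z\cap Y)_\QQ .
\]
They are multiplicative for tensor products, and they commute with each other and with Chern classes of vector bundles. If $Z\cap Y=\{\m\}$, then
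\begin{equation}\label{eq:localrr}
\chi(F\otimes\beta)=\ch(F)\bigl(\tau(\beta)\bigr)\qquad\text{for all }\beta\in G_0(Z)_\QQ.
\end{equation}
Following \cite{Kur}, a cycle on $\spec R$ is \emph{numerically trivial} if it is killed by $\ch(F)$ for every perfect complex $F$ with homology of finite length.

\subsection{Alterations and intersection cohomology}\label{subsec:ih}
Let $Y$ be a projective scheme of pure dimension $n\ge1$ over a perfect field.

\begin{definition}
A \emph{smooth cover} of $Y$ is a surjective morphism $\pi\colon Y'\to Y$, with $Y'$ smooth and projective over the ground field, such that each component of $Y'$ is an alteration of a reduced irreducible component of $Y$.
\end{definition}

Smooth covers exist by de Jong's theorem \cite{dJ}. By the same paper, an integral scheme which is projective and flat over a complete discrete valuation ring has a regular projective alteration.

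Now suppose that the ground field $K$ is algebraically closed or is a finite extension of $\QQ_p$. Let $j\colon U\to Y$ be a dense open subset with $U_{\mathrm{red}}$ smooth, and set
\[
I_Y=j_{!*}(\Ql[n])[-n],\qquad IH^m(Y,\Ql(r))=H^m(Y,I_Y(r)).
\]
The complex $I_Y$ lives in non-negative degrees, and there is a canonical map $\iota\colon\Ql\to I_Y$ which is the identity on $U$. We use the following results of \cite[\S\S2.1, 5.3, 5.4 and 6]{BBD}.
\begin{enumerate}[label=(IH\arabic*)]
\item\label{ih:support} If $K$ is algebraically closed and $Z\subseteq Y$ is a finite set of closed points, then $H^m_Z(Y,I_Y)=0$ for $m\le n$.
\item\label{ih:hl} If $h$ is the first Chern class of an ample line bundle, then for $b\le n$ the map
\[
h^{n-b}\colon IH^b(Y_{\overline K},\Ql)\to IH^{2n-b}(Y_{\overline K},\Ql(n-b))
\]
is an isomorphism.
\item\label{ih:dec} If $\pi\colon Y'\to Y$ is a smooth cover and $C=R\pi_*\Ql[n]$, then the perverse sheaves $\pH^a(C)$ become semisimple over $\overline K$. Moreover, an ample class $\eta$ on $Y'$ induces isomorphisms $\eta^a\colon\pH^{-a}(C)\to\pH^a(C)(a)$ for $a\ge0$.
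\end{enumerate}
We also use Deligne's splitting criterion \cite{De1,De4}: if a bounded complex $C$ has a map $C\to C(1)[2]$ whose powers induce isomorphisms as in \ref{ih:dec}, then $C$ is the direct sum of its shifted cohomology objects. The criterion is formal, so it applies over $K$ itself.

\section{Classes which vanish on a smooth cover}

We keep the notation of Section \ref{subsec:ih} and fix a smooth cover $\pi\colon Y'\to Y$. That pullback to $Y'$ factors through intersection cohomology is well known over an algebraically closed field; see \cite{BBFGK,Web,BE}. We need it over a $p$-adic field too, so we include the argument, which follows Weber's.

\begin{lemma}\label{lem:factor}
The unit $\Ql\to R\pi_*\Ql$ factors through $\iota\colon\Ql\to I_Y$.
\end{lemma}
\begin{proof}
Shrink $U$ so that $\pi$ is finite over $U$ and $\pi_*\Ql$ is lisse there. Let $C=R\pi_*\Ql[n]$ and $P=\pH^0(C)$, so that $j^*C=j^*P$. By \ref{ih:dec} and Deligne's criterion there is a map $P\to C$ which is the identity on $U$.

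The natural maps from $\pH^0(j_!j^*P)$ to $P$ and to $j_{!*}j^*P$ have the same kernel. Indeed, this can be checked over $\overline K$, where $P$ is the direct sum of $j_{!*}j^*P$ and a perverse sheaf supported outside $U$. Hence there is a map $j_{!*}j^*P\to P$ which is the identity on $U$.

Composing these two maps with the intermediate extension of the unit $\Ql[n]\to j^*P$ on $U$ gives a map $u\colon I_Y\to R\pi_*\Ql$. The element
\[
u\circ\iota\in\Hom(\Ql,R\pi_*\Ql)=H^0(Y',\Ql)
\]
equals $1$ on the dense open set $\pi^{-1}(U)$. Therefore it equals $1$.
\end{proof}

We deduce two criteria for a class to vanish on $Y'$. The first will be applied to the special fibre and the second to the generic fibre.

\begin{proposition}\label{prop:point}
Let $K$ be algebraically closed and let $Z\subseteq Y$ be a finite set of closed points. If $m\le n$ and $\alpha\in H^m(Y,\Ql(r))$ comes from $H^m_Z(Y,\Ql(r))$, then $\pi^*\alpha=0$.
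\end{proposition}
\begin{proof}
The class $\iota(\alpha)$ comes from $H^m_Z(Y,I_Y(r))$, which is zero by \ref{ih:support}. Now apply Lemma \ref{lem:factor}.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
Let $K$ be a finite extension of $\QQ_p$ and let $h\in H^2(Y,\Ql(1))$ be the first Chern class of an ample line bundle. If $m<n$ and $\xi\in H^m(Y,\Ql(r))$ satisfies $h\xi=0$, then $\pi^*\xi=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:factor} it is enough to show that $h$ is injective on $IH^m(Y,\Ql(r))$. By \ref{ih:hl}, Deligne's criterion applies to the direct image of $I_Y[n]$ on $\spec K$. Hence the Hochschild--Serre spectral sequence
\[
E_2^{a,b}=H^a\bigl(K,IH^b(Y_{\overline K},\Ql(r))\bigr)\Longrightarrow IH^{a+b}(Y,\Ql(r))
\]
degenerates for every $r$. Multiplication by $h$ preserves the resulting filtrations. On the graded pieces of $IH^m(Y,\Ql(r))$ it is induced by the maps
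\[
h\colon IH^b(Y_{\overline K},\Ql(r))\to IH^{b+2}(Y_{\overline K},\Ql(r+1)),\qquad b\le m<n.
\]
Each of these has the Galois equivariant left inverse $(h^{n-b})^{-1}\circ h^{n-b-1}$, so it is injective on Galois cohomology. Thus $h$ is injective on every graded piece, and hence injective.
\end{proof}

The first criterion already settles the case of a ground field.

\begin{corollary}\label{cor:field}
Let $Y$ be a projective scheme of pure dimension $n\ge1$ over any field, and let $F$ be a perfect complex which is acyclic outside a finite set of closed points. If $2\dim\Supp\N\le n$, then $\chi_F(\N)=0$.
\end{corollary}
\begin{proof}
We may assume that the field is algebraically closed. By Proposition \ref{prop:point}, $\pi^*\ch_j(F)=0$ for $2j\le n$. Let $W\subseteq Y$ be integral with $2\dim W\le n$. The closure of a closed point of the generic fibre of $\pi^{-1}(W)\to W$ is an alteration $W_1$ of $W$ contained in $Y'$. Let $T$ be a smooth projective alteration of $W_1$. Then $\ch_j(F)$ vanishes on $T$ for all $j\le\dim T$, so $\chi_F(T)=0$ by Lemma \ref{lem:rr}. We conclude by Lemma \ref{lem:devissage}.
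\end{proof}

\section{A local class of small degree is a boundary from the generic fibre}\label{sec:padic}

In this section $V$ is the ring of integers of a finite extension $K$ of $\QQ_p$, with residue field $k$. We fix a flat projective $V$-scheme $X$ whose generic fibre has pure dimension $n\ge1$. The special fibre then also has pure dimension $n$. Let $Z\subseteq X_k$ be a finite set of closed points, and let $h$ be the first Chern class of an ample line bundle on $X$. Our goal is the following theorem.

\begin{theorem}\label{thm:padic}
Let $F$ be a perfect complex on $X$ which is acyclic outside $Z$. If $\N$ is a coherent sheaf with $2\dim\Supp\N\le n$, then $\chi_F(\N)=0$.
\end{theorem}

We first record two consequences of Deligne's theorem that $H^q$ of a proper scheme over a finite field has Frobenius weights at most $q$ \cite[3.3.4]{De3}.

\begin{lemma}\label{lem:weights}
Let $Y'\to X_k$ be a smooth cover. Then for every $j$:
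\begin{enumerate}[label=\emph{(\alph*)}]
\item $H^{2j-1}(X,\Ql(j))=0$.
\item The pullback $H^{2j}(X,\Ql(j))\to H^{2j}(Y'_{\bar k},\Ql(j))$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ be the geometric Frobenius. Proper base change identifies the cohomology of $X$ with that of $X_k$, so there are exact sequences
\[
0\to H^{m-1}(X_{\bar k},\Ql(j))_\Phi\to H^m(X,\Ql(j))\to H^m(X_{\bar k},\Ql(j))^\Phi\to0 .
\]
For $q<2j$ the group $H^q(X_{\bar k},\Ql(j))$ has negative weights, so it has neither invariants nor coinvariants. This proves (a), and shows that $H^{2j}(X,\Ql(j))=H^{2j}(X_{\bar k},\Ql(j))^\Phi$.

For (b), let $Y'_a$ be the $(a+1)$-fold fibre product of $Y'$ over $X_k$. Cohomological descent for proper surjections \cite[\S5.3]{De2} gives a spectral sequence
\[
E_1^{a,q}=H^q((Y'_a)_{\bar k},\Ql(j))\Longrightarrow H^{a+q}(X_{\bar k},\Ql(j)).
\]
The kernel of $H^{2j}(X_{\bar k},\Ql(j))\to H^{2j}(Y'_{\bar k},\Ql(j))$ is therefore filtered by subquotients of the groups $E_1^{a,2j-a}$ with $a\ge1$. These have negative weights, so the kernel contains no non-zero $\Phi$-invariant vector.
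\end{proof}

Consider the localization sequence
\begin{equation}\label{eq:localization}
H^{2j-1}(X,\Ql(j))\to H^{2j-1}(X_K,\Ql(j))\xrightarrow{\ \partial\ }H^{2j}_{X_k}(X,\Ql(j))\to H^{2j}(X,\Ql(j)).
\end{equation}
By Lemma \ref{lem:weights}(a), the map $\partial$ is injective for every $j$.

\begin{proposition}\label{prop:boundary}
Suppose that $2j\le n$ and that $c\in H^{2j}_{X_k}(X,\Ql(j))$ comes from $H^{2j}_Z(X,\Ql(j))$. Then $c=\partial\xi$ for a class $\xi\in H^{2j-1}(X_K,\Ql(j))$ which vanishes on every smooth cover of $X_K$.
\end{proposition}
\begin{proof}
The image of $c$ in $H^{2j}(X_{\bar k},\Ql(j))$ is supported on the finite set $Z_{\bar k}$. By Proposition \ref{prop:point} it vanishes on a smooth cover. By Lemma \ref{lem:weights}(b), $c$ therefore maps to zero in $H^{2j}(X,\Ql(j))$, and \eqref{eq:localization} gives a class $\xi$ with $\partial\xi=c$.

Any line bundle on $X$ is trivial on a neighborhood of $Z$. By excision, $h$ acts as zero on cohomology with supports in $Z$. Hence $\partial(h\xi)=hc=0$. Since $\partial$ is injective on $H^{2j+1}(X_K,\Ql(j+1))$, we get $h\xi=0$. As $2j-1<n$, Proposition \ref{prop:lefschetz} applies to $\xi$.
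\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:padic}]
We verify the hypothesis of Lemma \ref{lem:devissage}. Let $W\subseteq X$ be an integral closed subscheme of dimension $i$, with $2i\le n$. If $W\subseteq X_k$, then $\chi_F(W)=0$ by Corollary \ref{cor:field} applied to the derived restriction of $F$ to $X_k$. So we may assume that $W$ is flat over $V$.

Choose a smooth cover $\pi\colon Y'\to X_K$ and an embedding $Y'\subseteq\PP^r_K$. As in the proof of Corollary \ref{cor:field}, there is an alteration $W_1$ of $W_K$ contained in $Y'$. Embed $W_1$ in $\PP^r_K\times W_K$ as a graph, and let $T$ be a regular projective alteration of its closure in $\PP^r_V\times_VW$. Then $T$ is an alteration of $W$, and the generic fibre of $\rho\colon T\to X$ factors through $Y'$.

Let $j\le i$. By Proposition \ref{prop:boundary} we have $\ch_j^{X_k}(F)=\partial\xi$ with $\pi^*\xi=0$. Since \eqref{eq:localization} is compatible with pullback,
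\[
\ch_j^{T_k}(L\rho^*F)=\rho^*\partial\xi=\partial(\rho_K^*\xi)=0 .
\]
Thus $\chi_F(T)=0$ by Lemma \ref{lem:rr}.
\end{proof}

\section{Passage to local rings and applications}

\subsection{Specializing the residue field}
By a \emph{Cohen ring} we mean a complete discrete valuation ring of characteristic zero whose maximal ideal is generated by a prime number $p$.

\begin{proposition}\label{prop:cohen}
Let $V$ be a field or a Cohen ring, and let $X$ be a flat projective $V$-scheme whose generic fibre has pure dimension $n\ge1$. Let $F$ be a perfect complex which is acyclic outside a finite set $Z$ of closed points. If $2\dim\Supp\N\le n$, then $\chi_F(\N)=0$.
\end{proposition}
\begin{proof}
We may assume that $\N=\OO_W$ with $W$ integral of dimension $i$. By Corollary \ref{cor:field} we may also assume that $V$ is a Cohen ring and that $W$ is flat over $V$. Represent $F$ by a bounded complex of vector bundles.

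By N\'eron desingularization \cite[\S4]{Art}, $V$ is a filtered colimit of smooth $\ZZ_{(p)}$-algebras $S$. By the limit theorems of \cite[\S\S8 and 11.2]{EGA4}, for $S$ far enough out in this system our data descend to flat projective $S$-schemes $W_S\subseteq X_S$, a closed subscheme $Z_S\subseteq X_S$ finite over $S/pS$, and a bounded complex of vector bundles $F_S$ acyclic outside $Z_S$. Consider the set of points of $\spec S$ over which $X_S$ has pure dimension $n$ and $W_S$ has dimension at most $i-1$. It is constructible \cite[\S9]{EGA4} and contains the image of $\spec V$. After enlarging $S$ we may assume that it is all of $\spec S$.

The complex $E=R\Gamma(W_S,F_S|_{W_S})$ is perfect over $S$, its formation commutes with base change, and it is acyclic over $S[1/p]$. Hence $\det E$ has a canonical trivialization $\sigma$ over $S[1/p]$, compatible with base change \cite{KM}. Let $D$ be the connected component of $\spec S/pS$ containing the image of the closed point of $\spec V$. Both $S$ and $S/pS$ are regular, so there is an integer $e$ such that $p^{-e}\sigma$ generates $\det E$ near $D$. Consequently, if $S\to V'$ is any map to a Cohen ring which sends the closed point into $D$, then $\chi(E\otimes^L_SV')$ equals $e$, up to a sign depending only on conventions.

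Choose a closed point of $D$. Its residue field is finite, and since $S$ is smooth the point lifts to a map $S\to V'$, where $V'$ is the ring of Witt vectors of that field. Then
\[
\chi_F(\OO_W)=\chi(E\otimes^L_SV)=\chi(E\otimes^L_SV'),
\]
and the last term is zero by Theorem \ref{thm:padic} applied to $X_S\times_S\spec V'$.
\end{proof}

\subsection{Algebraization}
The use of Artin approximation in problems of this kind goes back to Peskine and Szpiro \cite{PS}. We need to preserve both equidimensionality and the Euler characteristic, so we give the details.

\begin{proposition}\label{prop:algebraize}
Let $V$ be a field or a Cohen ring, and let $R$ be a local domain which is a finite extension of $A=V[[x_1,\dots,x_n]]$ with the same residue field. Let $F$ be a perfect complex over $R$ with homology of finite length, and let $N$ be a finitely generated $R$-module of dimension $i$. Then there are a flat projective $V$-scheme $X$ with generic fibre of pure dimension $n$, a perfect complex $\mathcal F$ on $X$ acyclic outside a finite set of closed points, and a coherent sheaf $\N$ with $\dim\Supp\N\le i$, such that
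\[
\chi_{\mathcal F}(\N)=\chi(F\otimes N).
\]
\end{proposition}
\begin{proof}
Let $t_1,\dots,t_d$ be the regular system of parameters of $A$ consisting of the $x_j$, together with $p$ if $V$ is a Cohen ring. Write $F_a=R^{r_a}$. We choose the following data.
\begin{enumerate}[label=(\roman*)]
\item An exact sequence $L_1\xrightarrow{\lambda}L_0\to L_{-1}$ of finite free $A$-modules with $\coker\lambda=R$. It exists because the torsion-free $A$-module $R$ embeds in a free one.
\item A finite free resolution $P$ of $N$ over $A$.
\item An element of $L_0$ lifting $1$, and bilinear maps $L_0\times L_0\to L_0$ and $L_0\times P_0\to P_0$ lifting the multiplication of $R$ and its action on $N$.
\item A complex $C$ with terms $C_m=\bigoplus_{a+b=m}P_b^{r_a}$ and the following two properties. Its differential does not increase $a$, and the part preserving $a$ is the differential of $P$ up to sign. The map $\epsilon\colon C\to F\otimes N$ given by the augmentations $P_0^{r_a}\to N^{r_a}$, and by zero on the other summands, is a chain map. Such a complex is obtained as an iterated mapping cone, by lifting the differentials of $F\otimes N$ one at a time.
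\item Elements $z_1,\dots,z_i\in(t)A$ and an integer $\nu\ge1$ such that $t_j^\nu N\subseteq(z)N$ for all $j$, together with null-homotopies of each $t_j^\nu$ on $F$ and on $C$. These exist for large $\nu$, because $\dim N=i$ and both complexes are perfect with homology of finite length.
\item Lifts to $L_0$ of the entries of the differentials and null-homotopies of $F$.
\end{enumerate}

Apart from exactness in (i) and (ii), every condition on these data says that certain vectors, depending polynomially on the data, vanish or lie in the image of a matrix depending polynomially on the data. This includes the conditions that (iii) defines a commutative ring structure on $\coker\lambda$ and a module structure on $H_0(P)$. After adding unknowns for preimages, we obtain a finite system of polynomial equations over $V[x]$ with a solution in $A$.

Let $A^h$ be the henselization of $V[x]$ at $(t)$. By Artin approximation \cite[Theorem 1.10]{Art}, for any $c$ the system has a solution in $A^h$ congruent to the given one modulo $(t)^c$. Denote the resulting objects by $R'$, $N'$, $F'$, $P'$ and $C'$. A complex of finite free $A$-modules which is sufficiently close to a given complex is exact wherever the given one is; see \cite{Eis} or \cite[Tag 07VF]{Stacks}. Since $A^h\to A$ is faithfully flat, for large $c$ the new sequence (i) is exact and $P'$ is a resolution of $N'$. Therefore $R'$ embeds in a free $A^h$-module, and filtering by $a$ shows that $\epsilon'\colon C'\to F'\otimes_{R'}N'$ is a quasi-isomorphism. The same filtration shows that $\epsilon$ is one. By (v), $\dim N'\le i$ and $F'$ is acyclic outside $V(t)$.

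We claim that $\chi(C')=\chi(C)$ as soon as $(t)^c\subseteq J=(t_1^\nu,\dots,t_d^\nu)$. The cone of a null-homotopic endomorphism of $C$ is $C\oplus C[1]$. Applying this $d$ times shows that the tensor product of $C$ with the Koszul complex on the $t_j^\nu$ is homotopy equivalent to $\bigoplus_bC[b]^{\binom db}$. Since $t_1^\nu,\dots,t_d^\nu$ is a regular sequence, it follows that
\[
\sum_m\length H_m(C/JC)\,u^m=(1+u)^d\sum_m\length H_m(C)\,u^m .
\]
The same identity holds for $C'$, and $C'/JC'=C/JC$. This proves the claim.

The solution in $A^h$ is defined over an \'etale $V[x]$-algebra $B$ having a maximal ideal $\n$ with $B_\n^h=A^h$. We obtain a finite $B$-algebra $R_B$, a finitely generated $R_B$-module $N_B$, and a perfect complex $F_B$ over $R_B$. After inverting an element outside $\n$, we may assume that $B$ is a domain, that $\n=(t)B$, that the sequence (i) is exact over $B$, and that every component of $\Supp N_B$ meets the finite set $Z=V(\n R_B)$. Then $R_B$ is torsion-free over $B$. Hence it is flat over $V$, and its generic fibre has pure dimension $n$.

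Let $X$ be the schematic closure of $\spec R_B$ in a projective space over $V$. The points of $Z$ are closed in $X$, and $F_B$ is acyclic outside $Z$, so $F_B$ extends by zero to a perfect complex $\mathcal F$ on $X$. Extend $N_B$ to a coherent sheaf $\N$ supported on the closure of $\Supp N_B$. Every component of this closure passes through a point of $Z$, where it has dimension at most $i$. An integral projective $V$-scheme has the same dimension at all of its closed points, so $\dim\Supp\N\le i$. Finally, $V$, $B_\n$, $A^h$, $A$ and $R$ all have the same residue field, so
\[
\chi_{\mathcal F}(\N)=\chi(C')=\chi(C)=\chi(F\otimes N).\qedhere
\]
\end{proof}

\subsection{Modules of small dimension: proof of Theorem \ref{thm:main}}
Completion preserves the lengths and dimensions involved, so we may assume that $R$ is complete and equidimensional. By additivity we may assume that $N=R/\p$ with $\p$ prime.

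Let $r=\dim\Supp F$. Since $\Supp F\cap V(\p)=\{\m\}$, prime avoidance gives $y_1,\dots,y_r\in\p$ with $\Supp F\cap V(y)=\{\m\}$. Let $\q\subseteq\p$ be a minimal prime of $(y)$. It has height at most $r$, and $R$ is catenary and equidimensional, so $\dim R/\q\ge d-r>0$. We have $F\otimes_RN=(F/\q F)\otimes_{R/\q}N$. Replacing $R$ by $R/\q$, we may therefore assume that $R$ is a complete domain of dimension $d>0$ and that $F$ has homology of finite length. We then have $2\dim N<d$, or $2\dim N\le d$ if $R$ contains a field.

If $\dim N=0$, then $\chi(F\otimes N)=\sum(-1)^a\rk F_a$, which is zero because $F$ is exact at the generic point. Assume that $\dim N\ge1$. By the Cohen structure theorem, $R$ is a finite extension of a ring $V[[x_1,\dots,x_n]]$ with the same residue field. If $R$ contains a field, then $V$ is a field and $n=d$. Otherwise $V$ is a Cohen ring and $n=d-1$. In both cases $2\le2\dim N\le n$, and Propositions \ref{prop:algebraize} and \ref{prop:cohen} give $\chi(F\otimes N)=0$.\qed

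\subsection{Numerically trivial cycles: proof of Corollary \ref{cor:numerical}}
An equidimensional quotient of a regular local ring is universally catenary, and hence formally equidimensional. Let $W\subseteq\spec R$ be an integral closed subscheme whose dimension is in the stated range, and let $F$ be a perfect complex with support $\{\m\}$. Write $[W]=\tau(\beta)$ with $\beta\in G_0(W)_\QQ$. By \eqref{eq:localrr} and Theorem \ref{thm:main},
\[
\ch(F)([W])=\chi(F\otimes\beta)=0 .
\]
Thus $[W]$ is numerically trivial.\qed

\subsection{Two perfect complexes: proof of Theorem \ref{thm:two}}
We follow the strategy of Roberts \cite{Ro1,Ro2}, with Theorem \ref{thm:main} in place of Foxby's theorem. Let $X=\spec R$, $Y=\Supp F$ and $Z=\Supp G$, and let $\Sigma\subseteq X$ be the closed set where $R$ is not a complete intersection. By symmetry we may assume that $\dim Y\le\dim Z$. Then $\dim Y<d/2$, and so
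\begin{equation}\label{eq:sigma}
\dim Y+2\dim\Sigma<d .
\end{equation}
Let $\tau_e\in A_e(X)_\QQ$ be the components of $\tau([R])$. By \eqref{eq:localrr} and multiplicativity,
\[
\chi(F\otimes G)=\sum_{a,b}\ch_a(F)\ch_b(G)(\tau_{a+b}).
\]
We show that every term is zero.

Suppose first that $b\ge d-\dim Z$. Then $b>\dim Y$, so $\ch_a(F)(\tau_{a+b})$ lies in $A_b(Y)_\QQ=0$. Since $\ch_a(F)$ and $\ch_b(G)$ commute, the term vanishes.

Now suppose that $b<d-\dim Z$. Then $\ch_b(G)([X])$ lies in $A_{d-b}(Z)_\QQ=0$. Over $U=X\smallsetminus\Sigma$ the embedding of $X$ in the spectrum of the given regular ring is a regular embedding. If $\mathcal E$ is its normal bundle, then $\tau([R])|_U=\td(\mathcal E)^{-1}\cap[U]$. As $\ch_b(G)$ commutes with Chern classes and with restriction to $U$, the class $\ch_b(G)(\tau_{a+b})\in A_a(Z)_\QQ$ restricts to zero on $Z\cap U$. It therefore comes from $A_a(Z\cap\Sigma)_\QQ$, where we may write it as $\tau(\beta)$ with $\beta\in G_0(Z\cap\Sigma)_\QQ$. By \eqref{eq:localrr} the term equals $\chi(F\otimes\beta)$, which is zero by \eqref{eq:sigma} and Theorem \ref{thm:main}.\qed

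\section{Conjectures and questions}\label{sec:conjectures}

Theorem \ref{thm:main} loses one dimension in mixed characteristic, because the fibres of $X$ have dimension $d-1$. We expect that this loss is unnecessary, so that the conjecture of Dao and Kurano holds for arbitrary singularities in the remaining case as well.

\begin{conjecture}\label{conj:middle}
Let $R$ be a complete local domain of mixed characteristic and dimension $2i$. If $F$ is a perfect complex with homology of finite length and $N$ is a finitely generated module of dimension $i$, then $\chi(F\otimes N)=0$.
\end{conjecture}

\begin{remark}
The reductions in Propositions \ref{prop:algebraize} and \ref{prop:cohen} lead to a scheme $X$ of relative dimension $n=2i-1$. Proposition \ref{prop:boundary} still applies to $\ch_j(F)$ for $j<i$. For $j=i$ its proof breaks down at two points: \ref{ih:support} says nothing in degree $n+1$, and $h$ need not be injective on $IH^n$ of the generic fibre.
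\end{remark}

The proof of Theorem \ref{thm:two} uses its hypothesis only through \eqref{eq:sigma}, and we do not know whether the resulting bound is the right one.

\begin{question}
Does Theorem \ref{thm:two} remain true if $d/4$ is replaced by $\gamma d$ for some constant $\gamma>1/4$?
\end{question}

\end{document}
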